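\documentclass{lmcs}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\bits}{\{0,1\}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\conj}{\mathcal{C}}
\newcommand{\dist}[1]{\lVert #1 \rVert_{\mathbb{T}}}
\newcommand{\gnorm}[1]{\lVert #1 \rVert_{g}}
\newcommand{\MOD}{\mathsf{MOD}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\ANDg}{\mathsf{AND}}
\newcommand{\ANY}{\mathsf{ANY}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\deferred}[1]{\begin{proof}Given in Appendix~\ref{#1}.\end{proof}}

\begin{document}

\title[Polynomial Systems over Composite Moduli]{Polynomial Systems over Composite Moduli:
Optimal Correlation Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Systems of modular constraints with arbitrary accepting sets were singled out by Beigel and Maciel as an obstacle to circuit lower bounds over composite moduli.
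  By work of Chattopadhyay, Wigderson and Lovett, the Boolean solutions of a \emph{linear} system modulo $m$ have correlation $2^{-\Omega(n)}$ with $\MOD_q$ when $q$ is coprime to $m$.
  We prove this for \emph{polynomial} systems of every fixed degree, over every fixed modulus and with any number of constraints, with the optimal exponent $\Omega(n/q^2)$.
  Consequently $\MAJ \circ \ANDg \circ \MOD_m \circ \ANDg_{O(1)}$ circuits with generalised modular gates need top fan-in $2^{\Omega(n)}$ to compute $\MOD_q$.
  The proof builds a variant of the Gowers norm which cannot increase when a function is restricted to the solutions of a system.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

A correlation bound says that no function in a given class predicts some target function noticeably better than a constant does.
Such bounds are a standard route to lower bounds for circuits with a majority gate at the output.
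For circuits that count modulo $m$ the natural target is $\MOD_q$, the indicator of the strings in $\bits^n$ whose Hamming weight is divisible by $q$, for some $q$ coprime to $m$.
Bourgain~\cite{Bourgain05} (see also~\cite{GRS05}) proved that one polynomial of constant degree modulo $m$ has correlation $2^{-\Omega(n)}$ with this target.
This paper is about what happens when there are many polynomials.

A \emph{polynomial system} modulo $m$ is a set of the form
\[
  S = \{ x \in \bits^n \mid P_1(x) \in A_1, \ldots, P_N(x) \in A_N \},
\]
where the $P_i$ are polynomials of degree at most $d$ over $\ZZ_m$, the \emph{accepting sets} $A_i \subseteq \ZZ_m$ are arbitrary, and $N$ is unrestricted.
If every $A_i$ is a singleton then the indicator of $S$ is an average of polynomial phases, and Bourgain's estimate applies to each of them.
The case of a prime power $m$ reduces to this one.
Modulo $6$, however, a constraint can say that an equation holds over $\FF_2$ \emph{or} another holds over $\FF_3$, and the expansion into phases then loses a factor exponential in $N$.

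Already for $d = 1$ this difficulty underlies a problem of Beigel and Maciel~\cite{BM97}, who asked for lower bounds against $\MAJ \circ \ANDg \circ \MOD_m$ circuits with arbitrary accepting sets.
Chattopadhyay and Wigderson~\cite{CW09} proved a correlation bound of $2^{-\Omega(n)}$ for linear systems when $m$ is a product of two distinct primes, and Chattopadhyay and Lovett~\cite{CL11} did so for every $m$.
Their results leave open whether the same bound holds in higher degree, even for quadratic systems modulo $6$.

We show that it does, for every $m$ and $d$.
Our main result (Theorem~\ref{thm:main}) provides a constant $\gamma > 0$ and a positive integer $\Delta$ dividing a power of $m$, both depending only on $m$ and $d$, such that
\[
  \Bigl| \Ex_{x \in \bits^n} \ind_S(x) \, e^{2 \pi i (\theta_1 x_1 + \cdots + \theta_n x_n)} \Bigr|
  \;\leq\; \exp\Bigl( - \gamma \sum_{j=1}^n \dist{\Delta \theta_j}^2 \Bigr)
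\]
for every system $S$ and all real $\theta_1, \ldots, \theta_n$.
Here $\dist{t}$ is the distance from $t$ to the nearest integer.
Each constraint may also involve a bounded number of polynomials instead of one.

The proof does not simplify or decompose the system.
It uses a closure property of single constraints, which is inherited by arbitrary intersections.
To a Boolean function $g$ on $K$ bits, called a \emph{gadget}, we attach a family of configurations of $2^K$ points in $\bits^n$, the \emph{$g$-cubes}, and a norm that averages over them.
When $g$ is the parity function these are the affine cubes of $\FF_2^n$ and the Gowers norm.
If a set contains the last vertex of a $g$-cube whenever it contains the others, then multiplying by its indicator is a contraction for this norm.
The norm of a character, on the other hand, is determined by one integer, the $K$-fold discrete derivative of $g$.
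Everything thus depends on finding a gadget for which all constraints modulo $m$ have the closure property, and whose derivative is invertible modulo $q$.
We obtain one by composing modular counting functions, one for each prime factor of $m$, with rapidly growing arities.

We give three applications.
First, for $q$ coprime to $m$, the Hamming weights of the solutions of any system are equidistributed modulo $q$, with additive error $\exp(-\gamma n/q^2)$.
The order of this exponent cannot be improved.
Secondly, circuits of type $\MAJ \circ \ANY_{\varepsilon n} \circ \ANDg \circ \ANY_{O(1)} \circ \MOD_m \circ \ANDg_{O(1)}$ need top fan-in $2^{\Omega(n)}$ to compute $\MOD_q$, for a small constant $\varepsilon > 0$, as soon as $q$ has a prime factor that does not divide $m$.
Thirdly, equidistribution holds for systems of constraints over any finite nilpotent group, which extends the theorem of~\cite{CL11} for abelian groups.

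\paragraph{Outline.}
Section~\ref{sec:systems} defines polynomial systems and collects the facts about degree that we need.
Gadgets and their cubes are the subject of Section~\ref{sec:gadgets}, where we construct a gadget for each modulus and degree.
Section~\ref{sec:norms} introduces the associated norms and proves the main theorem, and Section~\ref{sec:applications} derives the three applications.
Section~\ref{sec:related} compares our work with earlier results and methods.
Routine verifications are deferred to the appendices.

\section{Polynomial systems}
\label{sec:systems}

Let $R$ be a commutative ring.
Every function $f : \bits^n \to R$ is given by a unique multilinear polynomial over $R$, and the \emph{degree} of $f$ is the degree of that polynomial.
The degree of a product is at most the sum of the degrees, and every function of a single bit has degree at most $1$.

\medskip
\noindent\emph{Notation}.
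We write $[n] \defeq \{1, \ldots, n\}$ and $e(t) \defeq e^{2\pi i t}$.
The Hamming weight of a string $x$ is $|x|$, exclusive-or is $\oplus$, and $\ind_S$ is the indicator of $S$.
Expectations and probabilities over finite sets are uniform.

\begin{defi}
  Let $m \geq 2$ and $d, w \geq 1$.
  An \emph{$(m,d,w)$-constraint} is a set $\{x \in \bits^n \mid P(x) \in A\}$, where $A \subseteq \ZZ_m^w$ and each component of $P : \bits^n \to \ZZ_m^w$ has degree at most $d$.
  An \emph{$(m,d,w)$-system} is an intersection of any number of $(m,d,w)$-constraints.
\end{defi}

\begin{exa}[Some systems]\hfill
  \begin{enumerate}
    \item The satisfying assignments of a $d$-CNF form an $(m,d,1)$-system, for every $m$.
    \item Take polynomials $P_i$ over $\FF_2$ and $Q_i$ over $\FF_3$, all of degree at most $d$.
      By the Chinese Remainder Theorem, the condition $\bigwedge_{i \leq N} (P_i(x) = 0 \vee Q_i(x) = 0)$ defines a $(6,d,1)$-system with accepting sets $\{0,2,3,4\}$.
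      The Fourier coefficients of this subset of $\ZZ_6$ have absolute sum $5/3$, so expanding the constraints one by one costs a factor $(5/3)^N$.
  \end{enumerate}
\end{exa}

\subsection{Derivatives and degree}

\begin{defi}
  The \emph{top derivative} of $f : \bits^k \to R$ is
  \[
    \partial f \defeq \sum_{u \in \bits^k} (-1)^{k - |u|} f(u) \;\in\; R.
  \]
\end{defi}

This is the result of taking a finite difference in each of the $k$ variables.
It equals the coefficient of $u_1 \cdots u_k$ in the multilinear polynomial of $f$.

\begin{lem}
  \label{lem:second-point}
  If $f : \bits^k \to R$ has degree less than $k$ and $f(0) \neq 0$, then $f(u) \neq 0$ for some $u \neq 0$.
\end{lem}
\begin{proof}
  Otherwise $\partial f = \pm f(0) \neq 0$, and $f$ has degree $k$.
\end{proof}

\subsection{Passing to prime fields}

The next lemma is a well-known consequence of Lucas' theorem (see e.g.~\cite{BT94}).
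It allows us to work over fields throughout.

\begin{lem}
  \label{lem:prime-fields}
  Let $p^a$ be a prime power dividing $m$, let $P : \bits^n \to \ZZ_m^w$ have components of degree at most $d$, and let $v \in \ZZ_m^w$.
  The indicator of $\{x \mid P(x) \equiv v \pmod{p^a}\}$, viewed as a function to $\FF_p$, has degree at most $wd(p^a - 1)$.
\end{lem}
\deferred{app:systems}

\section{Gadgets}
\label{sec:gadgets}

A \emph{gadget} of \emph{arity} $K \geq 1$ is a function $g : \bits^K \to \bits$.
Its top derivative $\partial g$ is always computed in $\ZZ$.

\subsection{Cubes and closed sets}

\begin{defi}
  \label{def:cube}
  Let $g$ be a gadget of arity $K$.
  A \emph{$g$-cube} in $\bits^n$ is a map $x : \bits^K \to \bits^n$ whose coordinates have the form
  \[
    x_i(\omega) = s_i \oplus g\bigl(\lambda_{i,1}(\omega_1), \ldots, \lambda_{i,K}(\omega_K)\bigr)
    \qquad (i \in [n])
  \]
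  for some bits $s_i$ and some maps $\lambda_{i,\ell} : \bits \to \bits$.
  A set $S \subseteq \bits^n$ is \emph{$g$-closed} if every $g$-cube $x$ with $x(\omega) \in S$ for all $\omega \neq 0$ also has $x(0) \in S$.
\end{defi}

Any intersection of $g$-closed sets is $g$-closed.
This is why the number of constraints will play no role.
To show that a constraint is closed whatever its accepting set, we show that polynomials cannot tell the vertex $x(0)$ apart from all the other vertices.

\begin{defi}
  Let $p_1, \ldots, p_r$ be primes and $D_1, \ldots, D_r$ positive integers.
  A gadget $g$ is \emph{non-isolating} for the list $(p_j, D_j)_{j=1}^r$ if the following holds for every $n$, every $g$-cube $x$ in $\bits^n$, and all functions $Q_j : \bits^n \to \FF_{p_j}$ of degree at most $D_j$:
  if $Q_j(x(0)) \neq 0$ for all $j$, then there is an $\omega \neq 0$ such that $Q_j(x(\omega)) \neq 0$ for all $j$.
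\end{defi}

We allow $r = 0$.
Every gadget is non-isolating for the empty list, since any $\omega \neq 0$ will do.

\subsection{Composition of gadgets}

Given gadgets $h$ and $g$ of arities $k$ and $K$, their \emph{composite} is the gadget of arity $kK$ defined by
\[
  (h \circ g)(z_1, \ldots, z_k) \defeq h(g(z_1), \ldots, g(z_k)), \qquad z_1, \ldots, z_k \in \bits^K.
\]

\begin{lem}[Chain rule]
  \label{lem:chain}
  $\partial(h \circ g) = \partial h \cdot (\partial g)^k$.
\end{lem}
\begin{proof}
  Write $h(u) = \sum_{T \subseteq [k]} h_T \prod_{b \in T} u_b$ over $\ZZ$.
  Then $h \circ g = \sum_T h_T \prod_{b \in T} g(z_b)$, which is multilinear because the blocks $z_b$ are disjoint.
  Only the term $T = [k]$ contributes to the product of all $kK$ variables.
\end{proof}

The following lemma is the heart of the paper.
It adds one prime to the list, at the price of larger degrees for the others.

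\begin{lem}[Adding a prime]
  \label{lem:add-prime}
  Let $h$ be a gadget of arity $k$ whose degree over $\FF_{p_1}$ is at most $\delta$, where $\delta D_1 < k$.
  Let $g$ be non-isolating for $(p_j, 2^{k-1} D_j)_{j=2}^r$.
  Then $h \circ g$ is non-isolating for $(p_j, D_j)_{j=1}^r$.
\end{lem}
\begin{proof}
  Let $K$ be the arity of $g$.
  Take an $(h \circ g)$-cube $x$ in $\bits^n$, and functions $Q_j : \bits^n \to \FF_{p_j}$ of degree at most $D_j$ with $Q_j(x(0)) \neq 0$ for $j \in [r]$.
  Splitting the argument of $x$ into $k$ blocks of $K$ bits, we have
  \[
    x(\omega^1, \ldots, \omega^k) = X\bigl(y_1(\omega^1), \ldots, y_k(\omega^k)\bigr),
  \]
  where $y_1, \ldots, y_k$ are $g$-cubes in $\bits^n$ and $X : (\bits^n)^k \to \bits^n$ has coordinates
  \[
    X_i(u_1, \ldots, u_k) = s_i \oplus h(u_{1,i}, \ldots, u_{k,i}).
  \]
  If all arguments but $u_b$ are fixed, then $X_i$ is a function of the single bit $u_{b,i}$.
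  Hence $Q_j \circ X$ has degree at most $D_j$ in each argument $u_b$ separately.

  We first deal with the primes $p_2, \ldots, p_r$.
  We choose nonzero strings $a_1, \ldots, a_k \in \bits^K$ in turn.
  For $T \subseteq [k]$, let $a_T$ be the string whose $b$-th block is $a_b$ if $b \in T$, and $0$ otherwise.
  After $b$ choices we require
  \begin{equation}
    \label{eq:invariant}
    Q_j(x(a_T)) \neq 0 \qquad \text{for all } T \subseteq [b] \text{ and } 2 \leq j \leq r.
  \end{equation}
  For $b = 0$ this is our hypothesis.
  Suppose that $a_1, \ldots, a_{b-1}$ have been chosen.
  For $T \subseteq [b-1]$ and $u \in \bits^n$, let $X_T(u)$ be the value of $X$ when its $b$-th argument is $u$, and its $c$-th argument, for $c \neq b$, is $y_c(a_c)$ if $c \in T$ and $y_c(0)$ otherwise.
  For $2 \leq j \leq r$ put
  \[
    R_j(u) \defeq \prod_{T \subseteq [b-1]} Q_j(X_T(u)).
  \]
  This function has degree at most $2^{b-1} D_j \leq 2^{k-1} D_j$ over $\FF_{p_j}$.
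  Since $X_T(y_b(0)) = x(a_T)$, the invariant for $b - 1$ gives $R_j(y_b(0)) \neq 0$.
  As $g$ is non-isolating, there is an $a_b \neq 0$ with $R_j(y_b(a_b)) \neq 0$ for all $j \geq 2$.
  Now $X_T(y_b(a_b)) = x(a_{T \cup \{b\}})$, so \eqref{eq:invariant} holds for $b$.

  It remains to satisfy $Q_1$ at one of the points $a_T$ with $T \neq \emptyset$.
  Identify $T \subseteq [k]$ with its indicator vector $t \in \bits^k$.
  Then
  \[
    x_i(a_T) = s_i \oplus h\bigl(\mu_{i,1}(t_1), \ldots, \mu_{i,k}(t_k)\bigr),
  \]
  where $\mu_{i,b}(0)$ and $\mu_{i,b}(1)$ are the $i$-th bits of $y_b(0)$ and $y_b(a_b)$.
  So $x_i(a_T)$ has degree at most $\delta$ in $t$ over $\FF_{p_1}$, and $Q_1(x(a_T))$ has degree at most $\delta D_1 < k$.
  The latter is nonzero at $T = \emptyset$.
  By Lemma~\ref{lem:second-point} it is nonzero at some $T \neq \emptyset$.
  Then $a_T \neq 0$, and by \eqref{eq:invariant} none of $Q_1, \ldots, Q_r$ vanishes at $x(a_T)$.
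\end{proof}

\subsection{A gadget for every modulus}

As outer gadgets we use counting functions modulo $p$.
Their weights are chosen so that the top derivative has no prime factor other than $p$.

\begin{defi}
  For a prime $p$ and $\ell \geq 1$, the \emph{counting gadget} $h_{p,\ell}$ has the $(p-1)\ell$ inputs $u_{v,b}$ with $v \in [p-1]$ and $b \in [\ell]$.
  It takes the value $1$ exactly when $\sum_{v,b} v \, u_{v,b} \equiv 1 \pmod p$.
\end{defi}

\begin{lem}
  \label{lem:counting}
  The gadget $h_{p,\ell}$ has degree at most $p - 1$ over $\FF_p$, and $|\partial h_{p,\ell}| = p^{\ell - 1}$.
\end{lem}
\deferred{app:gadgets}

\begin{thm}
  \label{thm:gadget}
  For all $m, d, w$ there is a gadget $g$ such that
  \begin{enumerate}
    \item every $(m,d,w)$-system, in any number of variables, is $g$-closed;
    \item $\partial g$ is nonzero and divides a power of $m$.
  \end{enumerate}
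\end{thm}
\begin{proof}
  Factorise $m = p_1^{e_1} \cdots p_r^{e_r}$ and put $D_j \defeq wd(p_j^{e_j} - 1)$.
  Starting from $N_1 \defeq 1$, define
  \begin{equation}
    \label{eq:arities}
    \ell_j \defeq N_j D_j + 1, \qquad k_j \defeq (p_j - 1)\ell_j, \qquad N_{j+1} \defeq 2^{k_j - 1} N_j
    \qquad (j \in [r]).
  \end{equation}
  Let $g_{r+1}$ be the identity gadget of arity $1$, let $g_j \defeq h_{p_j, \ell_j} \circ g_{j+1}$, and take $g \defeq g_1$.
  Its arity is $K = k_1 \cdots k_r$.
  Claim (2) follows from Lemmas~\ref{lem:chain} and~\ref{lem:counting}.

  By downward induction, $g_j$ is non-isolating for $(p_i, N_j D_i)_{i=j}^r$.
  Indeed the list is empty for $j = r+1$, and the inductive step is Lemma~\ref{lem:add-prime} with $\delta = p_j - 1$, which applies because $(p_j - 1) N_j D_j < k_j$.
  In particular $g$ is non-isolating for $(p_j, D_j)_{j=1}^r$.

  For claim (1) it suffices to consider one constraint $\{u \mid P(u) \in A\}$.
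  Let $x$ be a $g$-cube with $P(x(\omega)) \in A$ for all $\omega \neq 0$.
  Let $Q_j : \bits^n \to \FF_{p_j}$ be the indicator of the set of $u$ with $P(u) \equiv P(x(0)) \pmod{p_j^{e_j}}$.
  It has degree at most $D_j$ by Lemma~\ref{lem:prime-fields}, and $Q_j(x(0)) = 1$.
  So there is an $\omega \neq 0$ with $Q_j(x(\omega)) \neq 0$ for all $j$.
  By the Chinese Remainder Theorem $P(x(0)) = P(x(\omega))$, which lies in $A$.
\end{proof}

\begin{exa}
  \label{exa:six}
  For $m = 6$ and $w = 1$, take $p_1 = 2$ and $p_2 = 3$.
  The gadget is the parity of $d + 1$ counting gadgets modulo $3$, and its arity is $K = (d+1)(d \, 2^{d+2} + 2)$.
\end{exa}

\section{Gadget norms}
\label{sec:norms}

In this section we turn the closure property into an estimate for exponential sums.
Until Theorem~\ref{thm:main}, $g$ is an arbitrary gadget of arity $K$.

\subsection{Averages over cubes}

A \emph{random $g$-cube} is obtained by choosing all the bits $s_i$, $\lambda_{i,\ell}(0)$ and $\lambda_{i,\ell}(1)$ of Definition~\ref{def:cube} independently and uniformly.
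We write $\conj$ for complex conjugation.

\begin{defi}
  For functions $f_\omega : \bits^n \to \CC$ indexed by $\omega \in \bits^K$, set
  \[
    \langle (f_\omega) \rangle_g \defeq \Ex_x \prod_{\omega \in \bits^K} \conj^{|\omega|} f_\omega(x(\omega)),
  \]
  where $x$ is a random $g$-cube.
  When every $f_\omega$ equals $f$ we write $\langle f \rangle_g$.
  The \emph{$g$-norm} of $f$ is $\gnorm{f} \defeq \langle f \rangle_g^{1/2^K}$.
\end{defi}

For fixed $s_1, \ldots, s_n$ these averages are ordinary box inner products, from which they inherit the following properties.

\begin{lem}
  \label{lem:gcs}
  The number $\langle f \rangle_g$ is real and nonnegative. Moreover
  \[
    |\langle (f_\omega) \rangle_g| \leq \prod_{\omega} \gnorm{f_\omega}
    \qquad \text{and} \qquad
    \Bigl| \Ex_{u \in \bits^n} f(u) \Bigr| \leq \gnorm{f}.
  \]
\end{lem}
\deferred{app:norms}

\begin{prop}[Contraction]
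  \label{prop:contraction}
  If $S \subseteq \bits^n$ is $g$-closed, then $\gnorm{\ind_S f} \leq \gnorm{f}$ for every $f : \bits^n \to \CC$.
\end{prop}
\begin{proof}
  For every $g$-cube $x$, closure says that $\prod_{\omega} \ind_S(x(\omega)) = \prod_{\omega \neq 0} \ind_S(x(\omega))$.
  Put $f_0 \defeq f$, and $f_\omega \defeq \ind_S f$ for $\omega \neq 0$.
  Then, by Lemma~\ref{lem:gcs},
  \[
    \gnorm{\ind_S f}^{2^K} = \langle (f_\omega) \rangle_g \leq \gnorm{f} \, \gnorm{\ind_S f}^{2^K - 1}.
  \]
  If $\gnorm{\ind_S f} = 0$ there is nothing to prove, and otherwise we divide.
\end{proof}

\subsection{Characters and the correlation bound}

For $\theta \in \RR^n$ define $\chi_\theta : \bits^n \to \CC$ by $\chi_\theta(u) \defeq e(\theta_1 u_1 + \cdots + \theta_n u_n)$.

\begin{lem}
  \label{lem:characters}
  With $\Delta \defeq |\partial g|$, we have
  \[
    \gnorm{\chi_\theta}^{2^K}
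    = \prod_{i=1}^n \Bigl( 1 - \frac{1 - \cos (2\pi \Delta \theta_i)}{2^K} \Bigr)
    \leq \exp\Bigl( - \frac{8}{2^K} \sum_{i=1}^n \dist{\Delta \theta_i}^2 \Bigr).
  \]
\end{lem}
\begin{proof}
  The coordinates of a random $g$-cube are independent.
  Hence $\langle \chi_\theta \rangle_g = \prod_i \Ex e(\theta_i Y_i)$, where $Y_i \defeq \sum_\omega (-1)^{|\omega|} x_i(\omega)$.

  If some $\lambda_{i,\ell}$ is constant, then $x_i(\omega)$ does not depend on $\omega_\ell$, and $Y_i = 0$.
  With the remaining probability $2^{-K}$ each $\lambda_{i,\ell}$ is the identity or negation.
  Negating an input or the output of a Boolean function only changes the sign of its top derivative, so in this case $Y_i = \pm \Delta$.
  Both signs are equally likely because $s_i$ is uniform.
  This proves the equality.

  Every factor of the product is nonnegative, as $K \geq 1$.
  The inequality now follows from $1 - y \leq \exp(-y)$ and $1 - \cos 2\pi t = 2 \sin^2 \pi t \geq 8 \dist{t}^2$.
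\end{proof}

\begin{thm}[Correlation bound]
  \label{thm:main}
  For all $m \geq 2$ and $d, w \geq 1$ there are a real $\gamma \in (0, 2]$ and a positive integer $\Delta$ dividing a power of $m$ with the following property.
  For every $n$, every $(m,d,w)$-system $S \subseteq \bits^n$ and every $\theta \in \RR^n$,
  \[
    \Bigl| \Ex_{u \in \bits^n} \ind_S(u) \chi_\theta(u) \Bigr|
    \leq \exp\Bigl( - \gamma \sum_{i=1}^n \dist{\Delta \theta_i}^2 \Bigr).
  \]
\end{thm}
\begin{proof}
  Let $g$ be the gadget of Theorem~\ref{thm:gadget} and $K$ its arity.
  Take $\Delta \defeq |\partial g|$ and $\gamma \defeq 8 \cdot 4^{-K}$.
  Since $S$ is $g$-closed, Lemma~\ref{lem:gcs} and Proposition~\ref{prop:contraction} give
  \[
    |\Ex \ind_S \chi_\theta| \leq \gnorm{\ind_S \chi_\theta} \leq \gnorm{\chi_\theta},
  \]
  and Lemma~\ref{lem:characters} bounds the right-hand side.
\end{proof}

\section{Applications of the correlation bound}
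\label{sec:applications}

In this section $\gamma$ and $\Delta$ are the constants that Theorem~\ref{thm:main} assigns to $(m,d,w)$.

\subsection{Equidistribution of Hamming weights}

For $S \subseteq \bits^n$, $q \geq 2$ and $b \in \ZZ$, put
\[
  \nu_S(b) \defeq \Pr_{u \in \bits^n}\bigl[\, u \in S \text{ and } |u| \equiv b \pmod q \,\bigr].
\]

\begin{thm}
  \label{thm:equidistribution}
  Let $S \subseteq \bits^n$ be an $(m,d,w)$-system, let $q \geq 2$ and let $b \in \ZZ$.
  \begin{enumerate}
    \item $|\nu_S(b) - \nu_S(b + \Delta)| \leq 2 \exp(-\gamma n / q^2)$.
    \item If $q$ is coprime to $m$, then $\bigl| \nu_S(b) - \frac{1}{q} \Pr[u \in S] \bigr| \leq \exp(-\gamma n / q^2)$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Put $c_a \defeq \Ex \ind_S(u) \, e(a|u|/q)$, so that $\nu_S(b) = \frac1q \sum_{a=0}^{q-1} c_a \, e(-ab/q)$.
  If $q \nmid a\Delta$ then $\dist{a\Delta/q} \geq 1/q$, and Theorem~\ref{thm:main} gives $|c_a| \leq \exp(-\gamma n/q^2)$.
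  The terms with $q \mid a\Delta$ cancel in $\nu_S(b) - \nu_S(b+\Delta)$, which proves (1).
  If $q$ is coprime to $m$ then it is coprime to $\Delta$.
  The only term with $q \mid a\Delta$ is then $a = 0$, and $c_0 = \Pr[u \in S]$.
  This proves (2).
\end{proof}

\begin{rem}
  \label{rem:optimal}
  The order $n/q^2$ of the exponent is the best possible.
  For $q \geq 3$ and $S = \bits^n$ we have $|c_1| = \cos(\pi/q)^n = \exp(-\Theta(n/q^2))$, so the error in (2) is at least $\frac1q \exp(-O(n/q^2))$ for some $b$.
  For $q = 2$ a single point gives the error $2^{-n-1}$.
\end{rem}

\begin{rem}
  The constants are explicit, so the degree may grow slowly with $n$.
  For instance, take $m = 6$, $w = 1$, a fixed $q$ coprime to $6$, and $d \leq (1 - \varepsilon) \log_2 \log_2 n$ for a fixed $\varepsilon > 0$.
  By Example~\ref{exa:six} we have $K = o(\log n)$, and the error in (2) is at most $\exp(-n^{1 - o(1)})$.
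\end{rem}

\subsection{Circuits with generalised modular gates}

We list the layers of a circuit from the output to the inputs.
A \emph{generalised $\MOD_m$ gate} tests whether a linear form in its inputs lies in a given subset of $\ZZ_m$, and this subset may vary from gate to gate.
An $\ANY_t$ gate computes an arbitrary Boolean function of at most $t$ inputs, and an $\ANDg_d$ gate is a conjunction of at most $d$ literals.
The $\ANDg$ and $\MOD_m$ gates have unbounded fan-in.
Thus the set accepted by an $\ANDg \circ \ANY_w \circ \MOD_m \circ \ANDg_d$ circuit is an $(m,d,w)$-system.

\begin{thm}
  \label{thm:circuits}
  Suppose that $q$ has a prime factor that does not divide $m$.
  If a circuit of type
  \[
    \MAJ \circ \ANY_t \circ \ANDg \circ \ANY_w \circ \MOD_m \circ \ANDg_d
  \]
  with generalised modular gates and top fan-in $M$ computes $\MOD_q$ on $n$ bits, then
  \[
    M \cdot 3^t \geq \frac{\exp(\gamma n / q^2)}{16 q}.
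  \]
\end{thm}
\deferred{app:applications}

For fixed $m, d, w, q$ and $t \leq \gamma n / (2q^2)$ this gives $M = 2^{\Omega(n)}$, however large the rest of the circuit is.
The disjunctive normal form shows that $M = O(2^n)$ suffices.

\begin{rem}
  The hypothesis on $q$ is necessary.
  Suppose that every prime factor of $q$ divides $m$, and let $p^a$ be a prime power dividing $q$.
  By Lemma~\ref{lem:prime-fields}, applied with modulus $p^a$, the condition $|u| \equiv 0 \pmod{p^a}$ is an equation of degree less than $q$ over $\FF_p$.
  Multiplying by $m/p$ turns it into an equation over $\ZZ_m$.
  So $\MOD_q$ is itself the indicator of an $(m,q,1)$-system.
\end{rem}

\subsection{Systems over nilpotent groups}

A \emph{program} over a finite group $G$~\cite{BST90} is a map $\pi : \bits^n \to G$ of the form $\pi(u) = \phi_1(u_{i_1}) \cdots \phi_L(u_{i_L})$, where $\phi_1, \ldots, \phi_L$ are maps from $\bits$ to $G$.
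The length $L$ is unrestricted and variables may be repeated.
A \emph{system over $G$} is an intersection of any number of sets $\{u \mid \pi(u) \in A\}$, each with its own program $\pi$ and its own $A \subseteq G$.
For abelian $G$ these are the linear systems of~\cite{CL11}.

\begin{lem}
  \label{lem:nilpotent}
  If $G$ is nilpotent of order $m \geq 2$, then every system over $G$ is an $(m, m, m^3)$-system.
\end{lem}
\deferred{app:applications}

Theorem~\ref{thm:equidistribution} therefore applies.

\begin{cor}
  For every nontrivial finite nilpotent group $G$ there is a $\gamma_G > 0$ such that
  \[
    \Bigl| \nu_S(b) - \frac1q \Pr[u \in S] \Bigr| \leq \exp(-\gamma_G \, n / q^2)
  \]
  for every system $S \subseteq \bits^n$ over $G$, every $q \geq 2$ coprime to $|G|$, and every $b$.
\end{cor}

\section{Related work, open questions and conclusions}
\label{sec:related}

The closest results are those of Chattopadhyay and Wigderson~\cite{CW09} and of Chattopadhyay and Lovett~\cite{CL11}.
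The latter contains the case $d = 1$ of Theorem~\ref{thm:equidistribution}(2) for fixed $q$, together with exponential lower bounds for $\MAJ \circ \ANDg \circ \ANY_{O(1)} \circ \MOD_m$ circuits.
Both papers analyse the structure of the linear forms in the system and rely on Bourgain's estimate~\cite{Bourgain05}.
Our argument needs neither step, and for constant degree it yields Bourgain's estimate on summing over the $m$ level sets of one polynomial.
We know of no published nontrivial bound, independent of the number of constraints, for $d \geq 2$ and arbitrary accepting sets when $m$ has two distinct prime factors.
Recent advances on neighbouring questions concern other models: single polynomials over $\FF_2$ of much larger degree~\cite{CHLLTV26}, and depth-two circuits with a modular gate at the output~\cite{Tomar26}.

Several ingredients of the proof have precedents.
Box averages entered complexity theory with the work of Babai, Nisan and Szegedy~\cite{BNS92}.
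Viola and Wigderson~\cite{VW08} bounded the correlation of polynomials with $\MOD_q$ by computing a norm of the character one coordinate at a time, and Lemma~\ref{lem:characters} follows their pattern.
Composing a function with a gadget before applying the Cauchy--Schwarz inequality is familiar from communication complexity~\cite{Chattopadhyay07,Sherstov11}.
Proposition~\ref{prop:contraction} is a higher-dimensional relative of the fact that $0$--$1$ matrices with no $2 \times 2$ submatrix containing exactly three ones are contractive Schur multipliers~\cite{Livshits95}.
Lemma~\ref{lem:second-point} is the observation behind Chevalley's theorem.
The strategy of Lemma~\ref{lem:add-prime}, namely to secure some primes on a whole subcube and then treat the remaining prime inside it, is that of Tardos and Barrington~\cite{TB98}.
What we add is the composite gadget on which this strategy can be run, and the use of the resulting closure property to handle all constraints at once.

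The dependence on the degree remains open.
The arity given by \eqref{eq:arities} is an iterated exponential in $d$, of height one less than the number of prime factors of $m$, whereas Bourgain's estimate for one polynomial remains useful up to degree $\varepsilon \log n$.
Substantially smaller non-isolating gadgets would have a further consequence.
If $\partial g \neq 0$ then $g$ depends on all of its $K$ inputs, so the identity map of $\bits^K$ is a $g$-cube.
The proof of Theorem~\ref{thm:gadget} then shows that no polynomial of degree $d$ modulo $m$ takes a value at $0$ that it takes nowhere else on $\bits^K$.
An arity polynomial in $d$ would therefore give a polynomial lower bound on the degree needed to represent the OR function modulo $m$, a problem that goes back to Barrington, Beigel and Rudich~\cite{BBR94}.

To summarise, for constant degree the passage from one polynomial to an arbitrary system affects only the constant in the exponent of the correlation with $\MOD_q$.
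Proposition~\ref{prop:contraction} holds for every function, so the same method applies to any other target whose $g$-norm can be estimated.

\clearpage
\appendix

\section{Supplementary material for Section~\ref{sec:systems}}
\label{app:systems}

\begin{proof}[Proof of Lemma~\ref{lem:prime-fields}]
  The indicator in question is the product of the indicators for the $w$ components, so we may assume $w = 1$.
  Lift the coefficients of $P - v - 1$ to nonnegative integers.
  The resulting integer polynomial is a sum $U = M_1 + \cdots + M_L$ of monomials of degree at most $d$, where repetitions and the constant monomial $1$ are allowed.

  Put $k \defeq p^a - 1$.
  Each $M_i$ takes values in $\bits$, so
  \[
    \binom{U(x)}{k} = \sum_{I \subseteq [L], \; |I| = k} \; \prod_{i \in I} M_i(x),
  \]
  which is a polynomial of degree at most $dk$ with integer coefficients.
  In base $p$, the number $k$ consists of $a$ digits equal to $p - 1$.
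  By Lucas' theorem, $\binom{U(x)}{k}$ is congruent modulo $p$ to $1$ if the last $a$ digits of $U(x)$ all equal $p - 1$, and to $0$ otherwise.
  The first case occurs exactly when $U(x) \equiv -1 \pmod{p^a}$, that is, when $P(x) \equiv v \pmod{p^a}$.
\end{proof}

\section{Supplementary material for Section~\ref{sec:gadgets}}
\label{app:gadgets}

\begin{proof}[Proof of Lemma~\ref{lem:counting}]
  Over $\FF_p$ we have $h_{p,\ell}(u) = 1 - (\sum_{v,b} v \, u_{v,b} - 1)^{p-1}$, which gives the bound on the degree.
  Over $\CC$, with $\zeta \defeq e(1/p)$, we have
  \[
    h_{p,\ell}(u) = \frac1p \sum_{t=0}^{p-1} \zeta^{-t} \prod_{v,b} \zeta^{t v u_{v,b}}.
  \]
  The top derivative of a product of functions of separate bits is the product of their differences.
  Hence
  \[
    \partial h_{p,\ell} = \frac1p \sum_{t=0}^{p-1} \zeta^{-t} \Bigl( \prod_{v=1}^{p-1} (\zeta^{tv} - 1) \Bigr)^{\ell}.
  \]
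  The term $t = 0$ vanishes.
  For $t \neq 0$ the numbers $\zeta^{tv}$ run through the roots of $1 + X + \cdots + X^{p-1}$, so the inner product equals $(-1)^{p-1} p$.
  Since $\sum_{t=1}^{p-1} \zeta^{-t} = -1$, we obtain $\partial h_{p,\ell} = -(-1)^{(p-1)\ell} p^{\ell - 1}$.
\end{proof}

\section{Supplementary material for Section~\ref{sec:norms}}
\label{app:norms}

We use the Gowers--Cauchy--Schwarz inequality in the following form~\cite[Appendix~B]{GT10}.
Let $Z$ be a finite nonempty set and $K \geq 1$.
For functions $F_\omega : Z^K \to \CC$ indexed by $\omega \in \bits^K$, put
\[
  \langle (F_\omega) \rangle_\square \defeq
  \Ex_{z^0, z^1 \in Z^K} \prod_{\omega \in \bits^K} \conj^{|\omega|} F_\omega(z_1^{\omega_1}, \ldots, z_K^{\omega_K}).
\]
If every $F_\omega$ equals $F$, this is a nonnegative real number, denoted by $\lVert F \rVert_\square^{2^K}$.
In general,
\begin{equation}
  \label{eq:box}
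  |\langle (F_\omega) \rangle_\square| \leq \prod_\omega \lVert F_\omega \rVert_\square.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:gcs}]
  Take $Z \defeq \bits^n$.
  For $f : \bits^n \to \CC$ and $s \in \bits^n$ define $f^s : Z^K \to \CC$ by
  \[
    f^s(z_1, \ldots, z_K) \defeq f\Bigl( \bigl( s_i \oplus g(z_{1,i}, \ldots, z_{K,i}) \bigr)_{i \in [n]} \Bigr).
  \]
  In a random $g$-cube the strings $z_\ell^\beta \defeq (\lambda_{i,\ell}(\beta))_{i \in [n]}$, for $\ell \in [K]$ and $\beta \in \bits$, are uniform in $Z$, and independent of each other and of $s$.
  Therefore $\langle (f_\omega) \rangle_g = \Ex_s \langle (f_\omega^s) \rangle_\square$.
  In particular $\langle f \rangle_g = \Ex_s \lVert f^s \rVert_\square^{2^K} \geq 0$.
  By \eqref{eq:box} and H\"older's inequality,
  \[
    |\langle (f_\omega) \rangle_g|
    \leq \Ex_s \prod_\omega \lVert f_\omega^s \rVert_\square
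    \leq \prod_\omega \Bigl( \Ex_s \lVert f_\omega^s \rVert_\square^{2^K} \Bigr)^{1/2^K}
    = \prod_\omega \gnorm{f_\omega}.
  \]
  For the last claim take $f_0 \defeq f$, and $f_\omega \defeq 1$ for $\omega \neq 0$.
  The vertex $x(0)$ is uniform in $\bits^n$ because $s$ is, so $\langle (f_\omega) \rangle_g = \Ex f$.
  The constant function $1$ has $g$-norm $1$, and the claim follows.
\end{proof}

\section{Supplementary material for Section~\ref{sec:applications}}
\label{app:applications}

\subsection*{Circuits with generalised modular gates}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
  This is the discriminator argument of~\cite{HMPST93}.
  Put $\eta \defeq \exp(-\gamma n/q^2)$.
  We may assume $\eta < 1/(16q)$, as the claim is trivial otherwise.
  Since $\Delta$ divides a power of $m$, the hypothesis gives $q \nmid \Delta$.
  We can therefore define $\sigma(u)$ to be $1$ if $|u| \equiv 0 \pmod q$, to be $-1$ if $|u| \equiv \Delta \pmod q$, and to be $0$ otherwise.
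  By Theorem~\ref{thm:equidistribution}(1),
  \begin{equation}
    \label{eq:sigma}
    |\Ex \ind_S \, \sigma| \leq 2\eta
  \end{equation}
  for every $(m,d,w)$-system $S$, including $S = \bits^n$.

  Let $F_1, \ldots, F_M$ be the inputs of the majority gate.
  Each $F_i$ is a Boolean function of the indicators of $t$ systems $S_1, \ldots, S_t$.
  Its multilinear expansion has the form $F_i = \sum_{T \subseteq [t]} \alpha_T \ind_{S_T}$, where $S_T \defeq \bigcap_{j \in T} S_j$ is again a system.
  The coefficient $\alpha_T$ is a signed sum of $2^{|T|}$ bits, so $\sum_T |\alpha_T| \leq 3^t$.
  By \eqref{eq:sigma}, $|\Ex F_i \, \sigma| \leq 2 \cdot 3^t \eta$.

  The circuit accepts exactly when $\sum_i F_i \geq \tau$, for an integer $\tau \in [M]$.
  As it computes $\MOD_q$, we have $(\sum_i F_i - \tau + \frac12) \, \sigma \geq \frac12 |\sigma|$ at every point.
  Taking expectations,
  \[
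    \tfrac12 \Pr\bigl[\, |u| \equiv 0 \pmod q \,\bigr]
    \leq \tfrac12 \Ex |\sigma|
    \leq 2 M 3^t \eta + 2 M \eta
    \leq 4 M 3^t \eta.
  \]
  Finally, for $0 < a < q$ we have $|\Ex e(a|u|/q)| \leq \cos(\pi/q)^n \leq \exp(-\pi^2 n/(2q^2)) \leq \eta$, because $\gamma \leq 2$.
  So the probability on the left is at least $1/q - \eta \geq 1/(2q)$.
  This gives $M 3^t \geq 1/(16 q \eta)$.
\end{proof}

\subsection*{Systems over nilpotent groups}

\begin{proof}[Proof of Lemma~\ref{lem:nilpotent}]
  The group $G$ is the direct product of its Sylow subgroups $G_p$.
  Each $G_p$ acts faithfully on $G$ by translation, and so embeds in $\mathrm{GL}_m(\FF_p)$.
  The upper unitriangular matrices form a Sylow $p$-subgroup of $\mathrm{GL}_m(\FF_p)$, so after conjugation we may assume that they contain the image of $G_p$.

  The $G_p$-component of a program $\pi$ is then a product $\prod_{\ell=1}^L (I + B_\ell(u))$.
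  Each $B_\ell(u)$ is strictly upper triangular and depends on one bit of $u$, so its entries have degree at most $1$.
  A product of $m$ strictly upper triangular $m \times m$ matrices is zero.
  Expanding, we find that every entry of the $G_p$-component has degree less than $m$ over $\FF_p$.

  Multiplication by $m/p$ embeds the additive group of $\FF_p$ in $\ZZ_m$ and preserves degree.
  There are at most $m$ primes and $m^2$ entries for each.
  So $\pi(u)$ is determined by at most $m^3$ polynomials of degree at most $m$ over $\ZZ_m$, and $\{u \mid \pi(u) \in A\}$ is an $(m, m, m^3)$-constraint.
\end{proof}

\end{document}
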